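\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Hn{\mathcal{H}^{n-1}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\homm{_{\mathrm{hom}}}
\newcommand\wto{\rightharpoonup}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Quasistatic evolution of phase-field functionals with linear growth]{Quasistatic cohesive fracture as a limit of phase-field evolutions with linear growth}
\author{Claude}
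\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that irreversible quasistatic evolutions driven by Ambrosio--Tortorelli functionals with \emph{linear} growth converge, in every dimension, to quasistatic evolutions of cohesive fracture whose memory variable is the maximal opening. The crack path is not prescribed, and the stiffness may oscillate periodically or randomly. In particular, we obtain the existence of evolutions with free crack path for Barenblatt laws with \emph{finite strength and no activation threshold}. We also show that, if the strength itself oscillates, the energy dissipated per unit crack length can exceed the homogenised toughness.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the limit, as $\eps\to0$, of the \emph{irreversible quasistatic evolutions} driven by
\begin{equation}\label{e:F}
F_\eps(u,\alpha)=\int f\big(\tfrac x\eps,\alpha,\nabla u\big)\dd x+\int\Big(\frac{\alpha^2}{\eps}+\eps|\nabla\alpha|^2\Big)\dd x .
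\end{equation}
Here $u$ is the displacement and $\alpha\in[0,1]$ is the damage. The integrand grows \emph{linearly} in $\nabla u$. Its slope at infinity $k(\alpha)$, the strength, decreases from $1$ to $0$.

For $f=(1-\alpha)^2f_0(y,\xi)$ and $v=1-\alpha$, these are the functionals analysed in \cite{ABS,AF}, whose stochastic homogenisation is due to Colasanto, Focardi, and Zeppieri \cite{CFZ}. The choice
\begin{equation}\label{e:hencky}
f(y,\alpha,\xi)=\min_p\big\{\tfrac12\mathsf c(y)|\xi-p|^2+k(\alpha)|p|\big\}
\end{equation}
gives the antiplane strength-degradation model of \cite{DOT,BMMZ,BM}. In both cases the $\Gamma$-limit is a \emph{cohesive} energy. When the strength does not oscillate, its surface density is
\begin{equation}\label{e:g}
g(s)=\min_{r\in[0,1]}\{k(r)s+2r^2\},\qquad s=|[u]|.
\end{equation}
This is a Barenblatt law: it is concave and bounded, with $g(0^+)=0$ and $g'(0)=1$. For other static approximations of such laws see \cite{CFI,Col}.

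$\Gamma$-convergence describes a single minimisation. In Fracture Mechanics, however, \eqref{e:F} is minimised repeatedly under a varying load, with the constraint that $\alpha$ cannot decrease \cite{BFM,BM}. The question is whether this process approximates the growth of a cohesive crack. In the brittle case the corresponding question was settled by Giacomini \cite{Gia}, building on the jump transfer of Francfort and Larsen \cite{FL}, and the homogenisation of evolutions was treated in \cite{GP}. In the cohesive case a limit model was proposed in \cite{BMMZ} on the basis of explicit solutions, and tested numerically in \cite{BM}. Its validity does not follow from the static theory: for a related damage model, the limit evolution need not be the one suggested by the $\Gamma$-limit \cite{Bon}.

Even the existence of the limit evolutions is an issue. Cohesive evolutions have been constructed along prescribed paths \cite{DZ,CLO} and in dimension one \cite{BCI}. Recently, Crismale and Friedrich \cite{CF} obtained the first existence result with free crack path in higher dimension. Their model has an \emph{activation threshold} $g(0^+)>0$, which is essential to their proof and excludes \eqref{e:g}.

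Our main result, Theorem~\ref{t:main}, states that the evolutions driven by \eqref{e:F} converge to globally stable cohesive evolutions satisfying the energy balance. The elastic energy, the dissipated energy, and the power converge at every time. Time-discrete evolutions are included, with no relation between the time step and $\eps$. As far as we know, in dimension $n\ge2$ this is the first convergence theorem for cohesive phase-field evolutions, and Corollary~\ref{c:exist} is the first existence theorem with free crack path and without threshold. We work with full gradients, so the mechanical setting is antiplane shear. The unloading rule is the one generated by \eqref{e:F}, as in \cite{BMMZ}; it differs from that of \cite{DZ,CF}.

\subsection{Convergence of the evolutions}
A sequence of phase fields leaves two traces on a limit crack. It lowers the strength to a value $k(a)$, and it stores a surface energy $2b^2$. One always has $a\le b$. The \emph{defect} $d=b-a$ is positive if, for instance, the crack wiggles or branches at small scales, and then global stability need not pass to the limit. The same obstruction was identified for sharp cracks in \cite{CF}. As in that paper, we prove convergence of the energies first, by a localised comparison between consecutive times, and stability afterwards. The description of the limit crack through an auxiliary $\Gamma$-limit goes back to \cite{GP}.

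Without a threshold, cracks nucleate with arbitrarily small energy, and a negligible initial defect could be amplified as they open. We exclude this by a \emph{damage transfer} estimate, Proposition~\ref{p:transfer}. For an arbitrary sequence with bounded energy, and away from complete damage, one can increase the phase field in such a way that
\[
a\ \text{ grows by at least }\ \theta(1-Cd),\qquad b\ \text{ grows by at most }\ \theta(1+Cd).
\]
The error is linear in both $\theta$ and $d$, so a Gronwall argument at each point of the crack gives $d\equiv0$. The damage we add is essentially $\theta\eps|\nabla(1-\eps^2\Delta)^{-1}(2\chi_E)|$, where $\partial E$ is an almost optimal microscopic crack. This requires no regularity of $E$. The operator $(1-\eps^2\Delta)^{-1}$ also underlies the approximations of the perimeter in \cite{SV,AVG}.

\subsection{Oscillating strength}
In Theorem~\ref{t:main} the stiffness may oscillate, but the strength may not. Theorem~\ref{t:counter} shows that this restriction cannot be dropped. For a periodic integrand in the class of \cite{CFZ}, the energy dissipated on a straight crack exceeds every value of the homogenised surface density. A similar toughening was found by Barchiesi \cite{Bar} for sharp cracks in composites with soft inclusions.

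\section{Preliminaries and set up}
\subsection{Notation}
We use \cite{AFP} for $BV$ functions and \cite{DM} for $\Gamma$-convergence.
\begin{enumerate}[label=(\alph*)]
\item We fix $n\ge2$, $N\ge1$, and bounded open sets $\Omega\subset U\subset\R^n$, with $\Omega$ Lipschitz. The Dirichlet boundary is $U\cap\partial\Omega$, and $\Omega_D:=U\cap\overline\Omega$.
\item\label{n:X} $X$ is the space of bounded $\varphi\in BV(U,\R^N)$ vanishing a.e.\ in $U\setminus\Omega$, and $X_0:=X\cap W^{1,1}(U,\R^N)$. Each $\varphi\in X$ is the $L^1$-limit of functions $\varphi_i\in X_0$ with $\int_U|\nabla\varphi_i|\to|D\varphi|(U)$. This follows from the strict approximation with prescribed trace \cite[Lemma~B.2]{Bil} and a truncation. As boundary datum one takes $0$ on $U\cap\partial\Omega$ and the trace of $\varphi$ on the rest of $\partial\Omega$.
\item Phase fields belong to $\cA:=H^1(U,[0,1])$, so they may spread across the Dirichlet boundary. We use their precise representatives, which have Lebesgue points $\Hn$-a.e.
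\item Rectifiable means Borel and countably $\Hn$-rectifiable. On such sets, a.e.\ refers to $\Hn$. We denote by $\cF$ the family of sets of finite perimeter $F\subset\Omega$ with $F\Subset U$. Up to a null set, each rectifiable subset of $\Omega_D$ is covered by countably many reduced boundaries $\partial^*F$ with $F\in\cF$.
\item $\cD$ is the set of Borel functions $a:\overline U\to[0,1]$, modulo $\Hn$-null sets, such that $\{a>0\}$ is a rectifiable subset of $\Omega_D$ and $M(a):=2\int a^2\dd\Hn<\infty$.
\item Integrable functions are identified with measures, and $\wto$ is weak$^*$ convergence of measures. $\Pi_\eta$ is the projection of $\R^N$ onto $\{|\zeta|\le\eta\}$.
\end{enumerate}

\subsection{Assumptions}
\begin{definition}[Admissible strength]
A function $k\in C([0,1])\cap C^3([0,1))$ is admissible if $k(0)=1$, $k(1)=0$, $k'<0$ on $[0,1)$, and $\varsigma(r):=4r/|k'(r)|$ has positive derivative on $[0,1)$.
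\end{definition}
Examples are $1-r$ and $(1-r)^2$. Setting $g(s,r):=k(r)s+2r^2$, we have
\begin{equation}\label{e:dg}
\partial_rg(s,r)=|k'(r)|\,(\varsigma(r)-s).
\end{equation}
Hence \eqref{e:g} has a unique minimiser $\mathsf a(s)$. It equals $\varsigma^{-1}(s)$ if $s<\varsigma(1^-)$, and $1$ otherwise. Moreover $g'(s)=k(\mathsf a(s))$.

\begin{remark}[Prescribed cohesive laws]\label{r:laws}
Let $s_c\in(0,\infty]$, and let $g\in C^1([0,\infty))$ be nondecreasing, smooth with $g''<0$ on $[0,s_c)$, and constant on $[s_c,\infty)$. Normalise it by $g(0)=0$, $g'(0)=1$, $\sup g=2$. Then $\mathsf a(s):=\sqrt{(g(s)-sg'(s))/2}$ is a smooth diffeomorphism of $[0,s_c)$ onto $[0,1)$. The function $k:=g'\circ\mathsf a^{-1}$ is admissible, with $\varsigma=\mathsf a^{-1}$, and \eqref{e:g} holds.
\end{remark}

\begin{definition}[Admissible integrand]
A Borel function $f:\R^n\times[0,1]\times\R^{N\times n}\to[0,\infty)$ is admissible if the following hold for some $L>0$, where $f_0(y,\xi):=f(y,0,\xi)$.
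\begin{enumerate}[label=(f\arabic*)]
\item\label{f1} $f(y,r,\xi)$ is nonincreasing in $r$ and convex in $\xi$, with $L$-Lipschitz gradient in $\xi$. Moreover $f(y,r,Q\xi)=f(y,r,\xi)$ for $Q\in O(N)$.
\item\label{f2} $k(r)f_0(y,\xi)\le f(y,r,\xi)\le k(r)|\xi|$ and $f_0(y,\xi)\ge|\xi|-L$.
\item\label{f3} There is $f\homm$ such that, for every ball $A$, the functionals $\int_Af_0(x/\eps,\nabla u)\dd x$, defined on $W^{1,1}$, $\Gamma(L^1)$-converge at every $u\in BV(A,\R^N)$ to
\[
F_0(u,A):=\int_Af\homm(\nabla u)\dd x+|D^su|(A).
\]
\end{enumerate}
\end{definition}
The integrand \eqref{e:hencky} satisfies \ref{f1} and \ref{f2} if $1/L\le\mathsf c\le L$, and so does $k(r)f_0$ whenever $f$ does. Given \ref{f1} and \ref{f2}, condition \ref{f3} holds with $f\homm=f_0$ if $f_0$ is independent of $y$. It also holds if $f_0$ is periodic, and almost surely if $f_0$ is stationary and ergodic \cite{AML}.

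By \ref{f1} and \ref{f2}, $f$ is $1$-Lipschitz in $\xi$. Since contractions are convex combinations of orthogonal matrices,
\begin{equation}\label{e:trunc}
f(y,r,\nabla\Pi_\eta(u))\le f(y,r,\nabla u).
\end{equation}
The function $f\homm$ is convex, with $0\le f\homm\le|\cdot|$. Adding linear maps to a recovery sequence gives $f\homm(\xi+\xi')+f\homm(\xi-\xi')\le2f\homm(\xi)+L|\xi'|^2$. Hence $Df\homm$ exists and is bounded and $L$-Lipschitz.

\subsection{Localisation}
\begin{lemma}\label{l:loc}
Let $h_j:U\times\R^{N\times n}\to[0,\infty)$ be Borel, convex and $1$-Lipschitz in $\xi$, with $h_j(\cdot,0)\le\rho\in L^1(U)$. Along a subsequence there are measures $H(\varphi,\cdot)\le|D\varphi|+\rho$ on $U$, for $\varphi\in X$, with two properties. First,
\begin{equation}\label{e:liminf}
\liminf_j\int_Ah_j(x,\nabla\varphi_j)\dd x\ge H(\varphi,A)
\end{equation}
whenever $A\subset U$ is open and $X_0\ni\varphi_j\to\varphi$ in $L^1$. Second, each $\varphi\in X$ has a recovery sequence, that is, one with $\int_Uh_j(x,\nabla\varphi_j)\dd x\to H(\varphi,U)$.
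\end{lemma}
\begin{proof}
Let $H',H''$ be the lower and upper $\Gamma$-limits of these integrals, extended by $+\infty$ outside $X_0$. By \cite[Theorem~16.9]{DM}, along a subsequence they have the same inner regular envelope $H$, which is superadditive. For a cut-off function $\psi$,
\[
h_j\big(x,\nabla(\psi\varphi^1+(1-\psi)\varphi^2)\big)\le\psi h_j(x,\nabla\varphi^1)+(1-\psi)h_j(x,\nabla\varphi^2)+|\nabla\psi||\varphi^1-\varphi^2|.
\]
Thus $H''(\varphi,A'\cup B)\le H''(\varphi,A)+H''(\varphi,B)$ for $A'\Subset A$, and $H(\varphi,\cdot)$ is a measure by the De Giorgi--Letta criterion. By \ref{n:X}, $H''(\varphi,A)\le(|D\varphi|+\rho)(\overline A\cap U)$, which gives the bound on $H$. Taking $B=U\setminus K$, with compact sets $K$ exhausting $U$, we also get $H''(\varphi,U)\le H(\varphi,U)$.
\end{proof}
In this situation we write $h_j\to H$. By \eqref{e:liminf}, every weak$^*$ limit of $h_j(\cdot,\nabla\varphi_j)$ dominates $H(\varphi,\cdot)$. Along recovery sequences, $h_j(\cdot,\nabla\varphi_j)\wto H(\varphi,\cdot)$. Like any $\Gamma$-convergence in a metric space, the convergence $h_j\to H$ passes to subsequences and has the Urysohn property.

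\section{Statements of the main results}
Fix $T>0$, a sequence $\eps_j\to0$, and a boundary displacement $w\in C^1(\R,H^1(U,\R^N))$ which is bounded in $L^\infty$ on bounded time intervals. We write displacements as $u=w(t)+\varphi$. For $\varphi\in X_0$ and $\alpha\in\cA$ set
\begin{gather*}
e_j(\alpha):=\frac{\alpha^2}{\eps_j}+\eps_j|\nabla\alpha|^2,\qquad M_j(\alpha):=\int_Ue_j(\alpha)\dd x,\\
W_j(t,\varphi,\alpha):=\int_\Omega f\big(\tfrac x{\eps_j},\alpha,\nabla w(t)+\nabla\varphi\big)\dd x,\\
V_j(t,\alpha):=\inf_{\varphi\in X_0}W_j(t,\varphi,\alpha),\qquad J_j(t,\alpha):=V_j(t,\alpha)+M_j(\alpha).
\end{gather*}
Their sharp counterparts, for $\varphi\in X$ and $a\in\cD$, are $M(a)$,
\[
W(t,\varphi,a):=\int_\Omega f\homm(\nabla w(t)+\nabla\varphi)\dd x+|D^c\varphi|(\Omega)+\int_{J_\varphi}k(a)|[\varphi]|\dd\Hn,
\]
and $V(t,a):=\inf_{\varphi\in X}W(t,\varphi,a)$. Note that $V(t,\cdot)$ is nonincreasing, and upper semicontinuous under $\Hn$-a.e.\ convergence.

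\begin{remark}[Dependence on time]\label{r:time}
As a function of $\nabla w\in L^2$, $V_j$ is convex and $|\Omega|^{1/2}$-Lipschitz, and $V_j-\frac L2\|\nabla w\|_{L^2(\Omega)}^2$ is concave. It therefore has an $L$-Lipschitz gradient. Hence the functions $V_j(\cdot,\alpha)$ form a precompact family in $C^1_{\rm loc}(\R)$, and their derivatives are equicontinuous on bounded intervals. The latter is also true of the functions $W(\cdot,\varphi,a)$.

Suppose that $v(\cdot,t)$ lies in the closure of this family and is nonincreasing in $t$. Then $t\mapsto v(\cdot,t)\in C^1_{\rm loc}$ is continuous outside a countable set. By dominated convergence, along partitions of $[0,t]$ with vanishing mesh,
\begin{equation}\label{e:riemann}
\sum_i\big(v(t_{i+1},t_{i+1})-v(t_i,t_{i+1})\big)\to\int_0^t\partial_1v(\tau,\tau)\dd\tau .
\end{equation}
\end{remark}

\begin{definition}[Phase-field evolutions]\label{d:evol}
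The maps $\alpha_j:[0,T]\to\cA$ form a sequence of phase-field evolutions if, for some $\varrho_j\to0$ and all $t\in[0,T]$:
\begin{enumerate}[label=(E\arabic*)]
\item $\alpha_j$ is nondecreasing in time;
\item\label{E2} $J_j(t,\alpha_j(t))\le J_j(t,\beta)+\varrho_j$ for all $\beta\in\cA$ with $\beta\ge\alpha_j(t)$, and for all $\beta\in\cA$ if $t=0$;
\item\label{E3} $J_j(t,\alpha_j(t))\le J_j(0,\alpha_j(0))+\int_0^t\partial_tV_j(\tau,\alpha_j(\tau))\dd\tau+\varrho_j$.
\end{enumerate}
\end{definition}

\begin{remark}[Incremental minimisation]\label{r:incr}
Energetic solutions starting from a minimiser satisfy the definition with $\varrho_j=0$. The usual time-discrete scheme satisfies it too, so such sequences always exist. Indeed, take any $m_j\to\infty$, and put $t_i=iT/m_j$ and $\alpha^{-1}=0$. Let $\alpha^i$ minimise $J_j(t_i,\cdot)$ among $\beta\ge\alpha^{i-1}$, up to an error $o(1/m_j)$, and set $\alpha_j:=\alpha^i$ on $[t_i,t_{i+1})$. Then \ref{E2} follows from the bound on $\partial_tV_j$. Condition \ref{E3} follows by testing with $\alpha^{i-1}$, summing over $i$, and using the equicontinuity of $\partial_tV_j$.
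\end{remark}

\begin{theorem}[Convergence of the evolutions]\label{t:main}
Let $k$ and $f$ be admissible and let $(\alpha_j)$ be a sequence of phase-field evolutions. There are a subsequence, independent of $t$, and a map $a:[0,T]\to\cD$ such that for every $t\in[0,T]$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $e_j(\alpha_j(t))\wto2a(t)^2\Hn$ as measures on $\overline U$, and $V_j(\cdot,\alpha_j(t))\to V(\cdot,a(t))$ in $C^1([0,T])$;
\item every sequence $(\varphi_j)\subset X_0$ which is bounded in $L^\infty$ and satisfies $W_j(t,\varphi_j,\alpha_j(t))-V_j(t,\alpha_j(t))\to0$ is precompact in $L^1$, and its cluster points minimise $W(t,\cdot,a(t))$ on $X$. Such sequences exist.
\end{enumerate}
For each $t$ let $\varphi(t)$ be any minimiser of $W(t,\cdot,a(t))$. Set $u(t):=w(t)+\varphi(t)$ and $\cE(t):=W(t,\varphi(t),a(t))+M(a(t))$. Then for every $t\in[0,T]$:
\begin{enumerate}[label=\textup{(\roman*)},start=3]
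\item \textup{(irreversibility)} $a(\tau)\le a(t)$ for $\tau\le t$;
\item \textup{(global stability)} $\cE(t)\le W(t,\hat\varphi,\hat a)+M(\hat a)$ for all $\hat\varphi\in X$ and $\hat a\in\cD$ with $\hat a\ge a(t)$; for $t=0$ no constraint on $\hat a$ is needed;
\item \textup{(energy balance)}
\[
\cE(t)=\cE(0)+\int_0^t\!\!\int_\Omega Df\homm(\nabla u(\tau))\cdot\nabla\dot w(\tau)\dd x\dd\tau;
\]
\item \textup{(memory)} $a(t)=\mathsf a(\mathsf m(t))$, where $\mathsf m(t)$ is the $\Hn$-essential supremum of the family $\{|[u(\tau)]|:0\le\tau\le t\}$ and $\mathsf a(\infty):=1$.
\end{enumerate}
\end{theorem}

The damage can be eliminated from the limit problem. By \eqref{e:dg},
\[
G(s,\mathsf m):=\min_{r\ge\mathsf a(\mathsf m)}g(s,r)=\begin{cases}g(s)&\text{if }s\ge\mathsf m,\\ g(\mathsf m)-g'(\mathsf m)(\mathsf m-s)&\text{if }s\le\mathsf m.\end{cases}
\]
Applying Theorem~\ref{t:main} to \eqref{e:hencky} with $\mathsf c=1$, and choosing uniformly bounded minimisers, we obtain the following.

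\begin{corollary}[Existence for Barenblatt laws]\label{c:exist}
Let $g$ be as in Remark~\ref{r:laws} and let $f\homm(\xi)=\min_p\{\frac12|\xi-p|^2+|p|\}$. There is a map $t\mapsto u(t)\in w(t)+X$, with maximal opening $\mathsf m(t)$, such that for every $t\in[0,T]$ the function $u(t)$ minimises
\[
\int_\Omega f\homm(\nabla u)\dd x+|D^cu|(\Omega)+\int_{\Omega_D}G(|[u]|,\mathsf m(t))\dd\Hn
\]
on $w(t)+X$, and the minimum value $\cE(t)$ satisfies the energy balance \textup{(v)}.
\end{corollary}

Our second result concerns $f(y,r,\xi)=(1-r)^2c(y)|\xi|$ with $n=2$ and $N=1$. We take
\begin{equation}\label{e:strip}
\Omega=(0,1)\times(-1,1),\quad U=(0,1)\times(-2,2),\quad w(t,x)=t\big(0\vee\tfrac{x_2+1}2\wedge1\big).
\end{equation}
Then $V_j$ is linear in $t\ge0$, so Definition~\ref{d:evol} still makes sense. For periodic $c$, the homogenised surface density $g\homm$ of \cite{CFZ} is at most $2$, as one sees by breaking a flat interface completely.

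\begin{theorem}[Toughening]\label{t:counter}
There are a periodic $c:\R^2\to\{1,2\}$, a time $T$, a sequence $\eps_j\to0$, and a sequence of phase-field evolutions for \eqref{e:strip} with the following property. The supports of $\alpha_j(T)$ lie in strips shrinking to the unit segment $[0,1]\times\{0\}$, while
\[
\liminf_jM_j(\alpha_j(T))>2\ge\sup g\homm .
\]
\end{theorem}

\section{The effective damage}
In this section and the next, $(\alpha_j)\subset\cA$ is any sequence with $\sup_jM_j(\alpha_j)<\infty$, and $e_j:=e_j(\alpha_j)$. Thus $\alpha_j\to0$ in $L^2$, and $e_j\ge2\alpha_j|\nabla\alpha_j|$.

\begin{definition}
The sequence $(\alpha_j)$ has \emph{effective damage} $a\in\cD$ if $k(\alpha_j(x))|\xi|\to H$ with $H(\varphi,\cdot)=k(a)|D\varphi|$. If also $e_j\wto\mu$ on $\overline U$, we write $\alpha_j\to(a,\mu)$.
\end{definition}
Testing with $\zeta\chi_F$, where $\zeta\in\R^N$ and $F\in\cF$, shows that $a$ is unique. It also shows that $a$ is \emph{local and monotone}: if $\alpha_j\le\alpha_j'$ in an open set, then the effective damages satisfy $a\le a'$ there.

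Given $\mu$, we define $b\ge0$ by letting $2b^2$ be the upper $(n-1)$-dimensional density of $\mu$. On each rectifiable set, $2b^2$ is a.e.\ the Radon--Nikodym derivative of $\mu$ with respect to $\Hn$.

When $F\in\cF$ is fixed and $\lambda_j\wto\lambda$, we write
\[
\la\lambda_j\ra:=\frac{\mathrm d\lambda}{\mathrm d|D\chi_F|}.
\]
This operation is linear and monotone, and $\la e_j\ra=2b^2$. Let $u_j\in BV(U,[0,1])$ converge to $\chi_F$ in $L^1$, and let $\Phi\ge0$ be Lipschitz. Lower semicontinuity of the total variation along $(u_j-\frac12)\Phi(\alpha_j)$ gives
\begin{equation}\label{e:calib}
\Phi(\alpha_j)|Du_j|+\tfrac12|\nabla\Phi(\alpha_j)|\le\lambda_j\quad\Longrightarrow\quad\Phi(0)\le\la\lambda_j\ra\ \text{ a.e.\ on }\partial^*F .
\end{equation}

We first show that the damage does not affect the diffuse part of the energy.

\begin{lemma}\label{l:diffuse}
Let $w\in H^1(U,\R^N)$ and $h_j\to H$. Assume that $h_j(x,\xi)\ge k(\alpha_j)f_0(x/\eps_j,\nabla w+\xi)$ in $\Omega$. Then $H(\varphi,\cdot)\ge F_0(w+\varphi,\cdot)$ on $\Omega\setminus S_\varphi$. The same holds with $f_0$ and $f\homm$ replaced by $|\xi|$.
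\end{lemma}
\begin{proof}
We may assume $e_j\wto\mu$. Let $(\varphi_j)$ be a recovery sequence, and set $u_j=w+\varphi_j$ and $u=w+\varphi$. Fix $\delta\in(0,\frac12)$, $\eta>0$, and $\zeta\in\R^N$. Let $\vartheta$ equal $1$ on $[0,\delta]$ and $0$ on $[2\delta,1]$, and be affine in between. The functions $z_j:=\vartheta(\alpha_j)\Pi_\eta(u_j-\zeta)$ converge to $z:=\Pi_\eta(u-\zeta)$. By \eqref{e:trunc} and convexity,
\[
f_0(x/\eps_j,\nabla z_j)\le k(2\delta)^{-1}h_j(x,\nabla\varphi_j)+\eta\delta^{-2}e_j .
\]
By \ref{f3}, $F_0(z,\cdot)\le k(2\delta)^{-1}H(\varphi,\cdot)+\eta\delta^{-2}\mu$ in $\Omega$.

On the Borel set $\{x\notin S_u:|\tilde u(x)-\zeta|<\eta\}$ we have $Dz=Du$ \cite[Proposition~3.92]{AFP}. Countably many such sets cover $\Omega\setminus S_u$, so the last inequality holds on $\Omega\setminus S_u$ with $u$ in place of $z$. Let $\eta\to0$ and then $\delta\to0$, and recall that $\Hn(S_w)=0$.
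\end{proof}

\begin{proposition}[Compactness]\label{p:comp}
Along a subsequence $\alpha_j\to(a,\mu)$. Moreover $a\le b$ $\Hn$-a.e., and hence $2a^2\Hn\le\mu$.
\end{proposition}
\begin{proof}
Extract a subsequence with $e_j\wto\mu$ and $k(\alpha_j)|\xi|\to H$. For each Borel set $B$, the functional $H(\cdot,B)$ is an $O(N)$-invariant seminorm on $X$, bounded by $|D\varphi|(B)$. Hence for $F\in\cF$ there is $a_F:\partial^*F\to[0,1]$ with $H(\zeta\chi_F,\cdot)=|\zeta|k(a_F)|D\chi_F|$ for all $\zeta\in\R^N$. For $B\subset\partial^*F$, oriented by the inner normal,
\[
|H(\varphi,B)-H(\zeta\chi_F,B)|\le\int_B|[\varphi]-\zeta|\dd\Hn .
\]
Approximating $[\varphi]$ by simple functions gives $H(\varphi,\cdot)=k(a_F)|D\varphi|$ on $\partial^*F$. In particular $a_F=a_{F'}$ a.e.\ on $\partial^*F\cap\partial^*F'$.

Fix a unit vector $\zeta$. By projection and truncation, $\zeta\chi_F$ has a recovery sequence $\zeta u_j$ with $0\le u_j\le1$. For rational $r_0\in(0,1)$ put $\kappa=1/\varsigma(r_0)$ and $\Phi(r)=(k(r_0)+2\kappa(r_0^2-r^2))^+$. Then $\Phi\le k$ by \eqref{e:dg}, and $\frac12|\nabla\Phi(\alpha_j)|\le\kappa e_j$. So \eqref{e:calib} yields
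\[
k(r_0)+2\kappa r_0^2\le k(a_F)+2\kappa b^2 .
\]
Thus $a_F\le r_0$ where $b<r_0$, and therefore $a_F\le b$ a.e.\ on $\partial^*F$.

Choose a countable union $\Sigma$ of sets $\partial^*F$ which maximises $\int_\Sigma b^2\dd\Hn\le\mu(\overline U)/2$. Define $a:=a_F$ on these sets and $a:=0$ outside $\Sigma$. For any other $F\in\cF$ we have $b=0$, and so $a_F=0$, a.e.\ on $\partial^*F\setminus\Sigma$. Hence $a\in\cD$ and $H(\varphi,\cdot)=k(a)|D\varphi|$ on $S_\varphi$. Outside $S_\varphi$ both measures equal $|D\varphi|$, by Lemma~\ref{l:diffuse}.
\end{proof}

\begin{proposition}[Convergence of the elastic energies]\label{p:elastic}
If $(\alpha_j)$ has effective damage $a$, then $V_j(\cdot,\alpha_j)\to V(\cdot,a)$ in $C^1_{\rm loc}(\R)$. Moreover, assertion \textup{(ii)} of Theorem~\ref{t:main} holds for $\alpha_j$ and $a$, at every $t$.
\end{proposition}
\begin{proof}
Fix $t$, write $w=w(t)$, and let $h_j:=\chi_\Omega f(x/\eps_j,\alpha_j,\nabla w+\xi)$. Suppose that $h_j\to H$ along a subsequence. By \ref{f2}, $\big|h_j-k(\alpha_j)|\xi|\big|\le L+|\nabla w|$ in $\Omega$. Hence the singular part of $H(\varphi,\cdot)$ is $k(a)|D^s\varphi|$.

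The absolutely continuous part vanishes outside $\Omega$. In $\Omega$ it is at least $f\homm(\nabla w+\nabla\varphi)$, by Lemma~\ref{l:diffuse}. For the converse, take balls $A'\Subset A\Subset\Omega$ and a recovery sequence for \ref{f3} on $A$. Truncate it, and join it outside $A'$ to any admissible sequence converging to $w+\varphi$. Since $f\le f_0$, this gives $H(\varphi,A')\le F_0(w+\varphi,A)$. Therefore $H(\varphi,U)=W(t,\varphi,a)$. The limit $H$ does not depend on the subsequence, so $h_j\to H$ along the whole sequence.

By \eqref{e:trunc}, the infimum defining $V_j$ may be restricted to $|w+\varphi|\le\|w\|_\infty$. Let $(\varphi_j)$ be bounded in $L^\infty$, with bounded energy, and take $\vartheta$ as in Lemma~\ref{l:diffuse} with $\delta=\frac14$. Then $\vartheta(\alpha_j)\varphi_j$ is bounded in $W^{1,1}(U)$, vanishes outside $\Omega$, and differs from $\varphi_j$ by $o(1)$ in $L^1$. So $(\varphi_j)$ is precompact in $L^1$, with cluster points in $X$. Convergence of the infima and of the almost minimisers follows. The convergence is in $C^1_{\rm loc}$ by Remark~\ref{r:time}.
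\end{proof}

\section{Transfer of damage}
If $\alpha_j\to(a,\mu)$, we call $d:=b-a\ge0$ the \emph{defect}. The next result is the core of the proof.

\begin{proposition}[Damage transfer]\label{p:transfer}
For every $\delta\in(0,\frac14)$ there is $C=C(k,\delta)$ with the following property. Let $\alpha_j\to(a,\mu)$, $F\in\cF$, and $\theta\in[0,1-3\delta)$. Along a subsequence there are $\tilde\alpha_j\in\cA$, with $\tilde\alpha_j\ge\alpha_j$ and $\tilde\alpha_j\to(\tilde a,\tilde\mu)$, such that
\[
\tilde a\ge a+\theta(1-Cd),\qquad\tilde b\le b+\theta(1+Cd)
\]
a.e.\ on $\Sigma:=\partial^*F\cap\{b+\theta<1-3\delta\}$.
\end{proposition}
\begin{proof}
We may assume $\theta>0$. We pass to subsequences without mention, so that the finitely many bounded sequences of measures below converge. Constants depend only on $k$ and $\delta$, and inequalities between densities hold a.e.\ on $\Sigma$.

\smallskip
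\textit{Step 1: microscopic cracks.} We claim that there are sets of finite perimeter $E_j\Subset\Omega$, with $\chi_{E_j}\to\chi_F$ in $L^1$, such that $\nu_j:=|D\chi_{E_j}|$ satisfies
\begin{equation}\label{e:cuts}
k(\alpha_j)\nu_j\wto k(a)|D\chi_F| .
\end{equation}
Take a recovery sequence $\zeta u_j$ for $\zeta\chi_F$, with $|\zeta|=1$ and $0\le u_j\le1$. Multiplying by a fixed cut-off function in $C_c^\infty(U)$ equal to $1$ near $\overline F$, we get $u_j\in W_0^{1,1}(\Omega)$. By density we may assume $u_j\in C^\infty_c(\Omega)$. Choose $\kappa_j\to0$ with $\|u_j-\chi_F\|_1\le\kappa_j^2$. The coarea formula provides a superlevel set $E_j$ of $u_j$, at a level in $(\kappa_j,1-\kappa_j)$, with
\[
\int k(\alpha_j)\dd\nu_j\le(1-2\kappa_j)^{-1}\int k(\alpha_j)|\nabla u_j|\dd x,\qquad\|\chi_{E_j}-\chi_F\|_1\le\kappa_j .
\]
On the other hand, let $(\alpha_j')$ be any sequence with effective damage $a'$. Then
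\begin{equation}\label{e:lowcuts}
\liminf_j\int_Ak(\alpha_j')\dd\nu_j\ge\int_Ak(a')\dd|D\chi_F|\qquad\text{for all open }A\subset U.
\end{equation}
This follows from \eqref{e:liminf} by mollifying $\chi_{E_j}$ at fixed $j$, because $\nu_j$-a.e.\ point is a Lebesgue point of $k(\alpha_j')$. Taking $\alpha_j'=\alpha_j$ proves \eqref{e:cuts}.

\smallskip
\textit{Step 2: the defect controls the damage on the crack.} Put
\[
r_1:=1-\theta-2\delta>\delta,\qquad e_j^+:=e_j\chi_{\{\alpha_j>r_1\}},
\]
so that $b<r_1-\delta$ on $\Sigma$. Let $p\in C^2([0,1])$ vanish on $[1-\delta,1]$. We claim that
\begin{equation}\label{e:conc}
\la p(\alpha_j)\nu_j\ra-\la e_j^+\ra\ge p(b)-Cd,
\end{equation}
where $C$ also depends on a bound for $\|p\|_{C^2}$. The measures $p(\alpha_j)\nu_j$ are bounded, since $|p|\le Ck$.

Fix a rational $r_0\in(0,r_1-\delta)$ and set $h(r):=k(r)-k(r_0)+2(r^2-r_0^2)/\varsigma(r_0)$. Then $h'=|k'|(\varsigma-\varsigma(r_0))/\varsigma(r_0)$. The functions $|k'|$ and $\varsigma'$ are bounded below on $[0,1-\delta]$, and $h$ increases on $[1-\delta,1]$. Hence
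\[
h(r)\ge(r-r_0)^2/C\qquad\text{on }[0,1].
\]
Let $\lambda:=p'(r_0)/k'(r_0)$ and $p_1:=p-\lambda k$. Then $|\lambda|\le C$ and $p_1'(r_0)=0$, so $|p_1(r)-p_1(r_0)|\le C(r-r_0)^2$ on $[0,1]$. Also $(r^2-r_1^2)^+\le\delta^{-2}(r-r_0)^2$.

We can therefore fix $K\le C$, independent of $r_0$, so large that $\hat p:=Kk+p\ge0$, that $\kappa:=(K+\lambda)/\varsigma(r_0)\ge1$, and that
\[
\hat p(r)-\hat p(r_0)+2\kappa(r^2-r_0^2)=(K+\lambda)h(r)+p_1(r)-p_1(r_0)\ge2(r^2-r_1^2)^+ .
\]
Consequently the function
\[
\Phi(r):=\big(\hat p(r_0)+2\kappa(r_0^2-r^2)+2(r^2-r_1^2)^+\big)^+
\]
satisfies $\Phi\le\hat p$ and $\frac12|\nabla\Phi(\alpha_j)|\le\kappa e_j-e_j^+$. By \eqref{e:calib} and \eqref{e:cuts},
\[
Kk(r_0)+p(r_0)+2\kappa r_0^2\le Kk(a)+\la p(\alpha_j)\nu_j\ra+2\kappa b^2-\la e_j^+\ra .
\]
Where $b<r_0$ we may drop the two terms containing $\kappa$. Letting $r_0\downarrow b$ and using $k(a)-k(b)\le Cd$ proves \eqref{e:conc}.

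Fix a smooth $\omega:[0,1]\to[0,1]$, equal to $1$ on $[0,r_1]$ and to $0$ on $[r_1+\delta,1]$, with $\|\omega\|_{C^2}\le C$. Set
\[
p_\theta(r):=\omega(r)\,\frac{k(r)-k(r+\theta)}\theta .
\]
Since $r+\theta\le1-\delta$ on the support of $\omega$ and $k\in C^3([0,1))$, we have $\|p_\theta\|_{C^2}\le C$. Applying \eqref{e:conc} to $0$, $-\omega$, and $p_\theta$ gives
\begin{equation}\label{e:three}
\la e_j^+\ra\le Cd,\qquad\la\omega(\alpha_j)\nu_j\ra\le1+Cd,\qquad\la p_\theta(\alpha_j)\nu_j\ra\ge p_\theta(b)-Cd .
\end{equation}

\smallskip
\textit{Step 3: an almost optimal profile around the crack.} We construct continuous functions $\gamma_j\in\cA$ with bounded $M_j(\gamma_j)$ and
\begin{equation}\label{e:profile}
\la e_j(\gamma_j)\ra\le2+Cd,\qquad\la(1-\gamma_j)\omega(\alpha_j)\nu_j\ra\le Cd .
\end{equation}
Let $\phi_j:=2\chi_{E_j}\omega(\alpha_j)-1$, extended by $-1$ to $\R^n$. Then $\phi_j\to2\chi_F-1$ in $L^1$, $|\phi_j|\le1$, and
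\begin{equation}\label{e:Dphi}
|D\phi_j|\le2\omega(\alpha_j)\nu_j+Ce_j^+ .
\end{equation}
Let $K_j$ be the kernel of $(1-\eps_j^2\Delta)^{-1}$ on $\R^n$, and define
\[
v_j:=K_j*\phi_j,\qquad z_j:=\eps_j\nabla v_j,\qquad\gamma_j:=|z_j| .
\]
We have $v_j+1\in W^{2,q}(\R^n)$ for all $q\in(1,\infty)$, so $z_j$ is continuous and belongs to $H^1$. The kernel $K_j$ is a radially decreasing probability density. Its one-dimensional marginal is $e^{-|x_1|/\eps_j}/(2\eps_j)$. Hence
\[
\|\partial_1K_j\|_1=2\int_{\R^{n-1}}K_j(0,x')\dd x'=\frac1{\eps_j},
\]
and the same holds in every direction. Thus $|v_j|\le1$ and $\gamma_j\le1$.

Set $q_j:=(v_j-\phi_j)^2/\eps_j+\eps_j|\nabla v_j|^2$. Since $\operatorname{div}z_j=(v_j-\phi_j)/\eps_j$ and $\nabla z_j$ is symmetric, in the sense of distributions
\begin{align*}
z_j\cdot D\phi_j&=q_j+\operatorname{div}\big((\phi_j-v_j)z_j\big),\\
\frac{|z_j|^2}{\eps_j}+\eps_j|\nabla z_j|^2&=q_j+\eps_j\operatorname{div}\big((\nabla z_j)z_j-z_j\operatorname{div}z_j\big).
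\end{align*}
Integrating the first identity over $\R^n$ and using \eqref{e:Dphi}, we see that $\int q_j$ is bounded. Since $\|\nabla z_j\|_2=\|\operatorname{div}z_j\|_2$, both $\|(\phi_j-v_j)z_j\|_1$ and $\eps_j\|z_j\|_2\|\nabla z_j\|_2$ are $O(\eps_j)$. So both divergence terms tend to zero in distributions. With \eqref{e:Dphi} and \eqref{e:three} we obtain
\begin{equation}\label{e:qup}
\la e_j(\gamma_j)\ra\le\la q_j\ra\le2\la\gamma_j\omega(\alpha_j)\nu_j\ra+Cd\le2+Cd .
\end{equation}

Next we bound $\la q_j\ra$ from below. Where $\alpha_j\le r_1$ we have $|\phi_j|=1$, hence $1-|v_j|\le|v_j-\phi_j|$. Elsewhere in $U$ we have $1/\eps_j\le\delta^{-2}e_j^+$. With $\Psi(v):=2v-v|v|$ it follows that
\[
|\nabla\Psi(v_j)|=2(1-|v_j|)|\nabla v_j|\le q_j+\delta^{-2}e_j^+\qquad\text{in }U .
\]
Since $\Psi(v_j)\to2\chi_F-1$ in $L^1(U)$, we get $\la q_j\ra\ge2-Cd$. Then \eqref{e:qup} gives $\la\gamma_j\omega(\alpha_j)\nu_j\ra\ge1-Cd$. Together with \eqref{e:three}, this proves \eqref{e:profile}.

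\smallskip
\textit{Step 4: conclusion.} Let $\tilde\alpha_j:=(\alpha_j+\theta\gamma_j)\wedge1$. By Proposition~\ref{p:comp} we may assume $\tilde\alpha_j\to(\tilde a,\tilde\mu)$. For all $\kappa>0$,
\[
e_j(\tilde\alpha_j)\le(1+\kappa)e_j+(1+\kappa^{-1})\theta^2e_j(\gamma_j).
\]
Passing to densities and optimising over rational $\kappa$ gives $\tilde b\le b+\theta(1+Cd)$.

Since $0\le\omega\le1$ and $k$ is Lipschitz on $[0,1-\delta]$,
\[
k(\alpha_j)-k(\tilde\alpha_j)\ge\omega(\alpha_j)\big(k(\alpha_j)-k(\tilde\alpha_j)\big)\ge\theta p_\theta(\alpha_j)-C\theta(1-\gamma_j)\omega(\alpha_j).
\]
Multiply by $\nu_j$ and use \eqref{e:lowcuts} for $\tilde\alpha_j$, together with \eqref{e:cuts}, \eqref{e:three}, and \eqref{e:profile}. This yields
\[
k(\tilde a)\le k(a)-k(b)+k(b+\theta)+C\theta d\le k(a+\theta)+C\theta d,
\]
where the last step uses the bound on $k''$. Since $k$ is decreasing and $|k'|\ge1/C$ on $[0,1-\delta]$, we conclude that $\tilde a\ge a+\theta-C\theta d$.
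\end{proof}

To use these competitors on a part of the crack only, we glue them to a second sequence.

\begin{proposition}[Comparison]\label{p:compare}
Let $\alpha_j\le\alpha_j'$, with $\alpha_j\to(a,\mu)$ and $\alpha_j'\to(a',\mu')$. Let $b$ and $d$ refer to $(\alpha_j)$. Fix $t$ and set
\[
\Lambda:=\liminf_j\,\inf\{J_j(t,\beta):\beta\in\cA,\ \beta\ge\alpha_j\}.
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $B\subset\overline U$ is Borel and $a=a'$ $\Hn$-a.e.\ on $B$, then
\[
\Lambda\le V(t,a')+\mu'(\overline U\setminus B)+\mu(B).
\]
\end{enumerate}
Assume in addition that $\mu'$ vanishes on $\Hn$-null sets. Let $S\subset\Omega_D$ be rectifiable, and let $\hat a\in\cD$ equal $a'$ outside $S$.
\begin{enumerate}[label=\textup{(\alph*)},start=2]
\item For every $\delta\in(0,1)$ there are $c_\delta,C_\delta>0$, depending only on $k$ and $\delta$, with this property. If $a\le\hat a\le1-\delta$ and $d\le c_\delta$ on $S$, then
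\[
\Lambda\le V(t,\hat a)+\mu'(\overline U\setminus S)+2\int_S\big(b+(\hat a-a)(1+C_\delta d)\big)^2\dd\Hn .
\]
\item If $a<\hat a$ and $d=0$ on $S$, then $\Lambda\le V(t,\hat a)+\mu'(\overline U\setminus S)+2\int_S\hat a^2\dd\Hn$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B_0,\dots,B_m$ be a Borel partition of $\overline U$. Suppose that $\alpha_j\le\beta_j^i\to(a^i,\mu^i)$ along a common subsequence. We claim that
\begin{equation}\label{e:glue}
\Lambda\le V\Big(t,\sum_ia^i\chi_{B_i}\Big)+\sum_i\mu^i(B_i).
\end{equation}
Fix $\varphi\in X$ and $\eta>0$. Choose compact sets $K_i\subset B_i$ such that the complement of their union has measure less than $\eta$ for $|D\varphi|+\sum_i\mu^i$. Let $(\psi_i)$ be a smooth partition of unity with $\psi_i=1$ near $K_i$, and put $\beta_j:=\sum_i\psi_i\beta_j^i\ge\alpha_j$. The terms containing $\nabla\psi_i$ are negligible in $M_j(\beta_j)$. Hence, by convexity,
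\[
\limsup_jM_j(\beta_j)\le\sum_i\int\psi_i\dd\mu^i\le\sum_i\mu^i(B_i)+\eta .
\]
Along a further subsequence $(\beta_j)$ has an effective damage, which equals $a^i$ on $K_i$ by locality. Proposition~\ref{p:elastic} then gives $\lim_jV_j(t,\beta_j)\le W(t,\varphi,\sum_ia^i\chi_{B_i})+\eta$. This proves \eqref{e:glue}, and (a) is a special case.

For (b), let $C$ be the constant of Proposition~\ref{p:transfer} for $\delta/4$. Choose $c_\delta$ with $Cc_\delta\le\frac12$ and $(1+2C)c_\delta<\delta/4$. On $S$, the function $\theta:=(\hat a-a)/(1-Cd)$ satisfies
\[
b+\theta<1-\tfrac34\delta,\qquad\theta(1+Cd)\le(\hat a-a)(1+4Cd).
\]
Take finitely many disjoint Borel sets $B_i\subset S\cap\partial^*F_i$, $i\ge1$, with $F_i\in\cF$, and constants $0\le\theta_i\le\inf_{B_i}\theta$. Let $\beta^i_j$ be given by Proposition~\ref{p:transfer} for $F_i$ and $\theta_i$. After removing an $\Hn$-null set from $B_i$, we have $\mu^i(B_i)\le2\int_{B_i}(b+\theta(1+Cd))^2\dd\Hn$. Apply \eqref{e:glue} with $\beta_j^0=\alpha_j'$ on the remaining set $B_0$.

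Now let the sets $B_i$ exhaust $S$ up to a null set, and let $\sum_i\theta_i\chi_{B_i}\to\theta$ a.e. Since $V(t,\cdot)$ is nonincreasing and upper semicontinuous, we obtain (b) with $C_\delta=4C$.

For (c), apply (b) on $S\cap\{a\le1-\delta\}$ with target $\hat a\wedge(1-\delta)$ there, and let $\delta\to0$.
\end{proof}

\section{Convergence of the evolutions}
\begin{proof}[Proof of Theorem~\ref{t:main}]
By \ref{E2} at $t=0$, \ref{E3}, and Remark~\ref{r:time}, $M_j(\alpha_j(t))$ is bounded uniformly in $j$ and $t$.

\smallskip
\textit{Step 1: choice of the subsequence.} By Proposition~\ref{p:comp} and a diagonal argument, we may assume that $\alpha_j(t)$ has an effective damage $a(t)$ for $t$ in a countable dense set containing $0$ and $T$. The map $a$ is nondecreasing and $M(a(t))$ is bounded. Hence its left and right limits agree outside a countable set of times, which we include by a second extraction. At any other time, monotonicity identifies every subsequential effective damage with this common limit. By the Urysohn property, $\alpha_j(t)$ thus has an effective damage $a(t)$ for every $t$.

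This gives (iii). Proposition~\ref{p:elastic} gives (ii) and the second part of (i). We set $P(t):=\partial_tV(t,a(t))$.

\smallskip
\textit{Step 2: summable errors.} Fix $t_*\in(0,T]$, and let $Q$ be the set of dyadic multiples of $t_*$ in $[0,t_*]$. From any subsequence we can extract another one such that $\alpha_j(t)\to(a(t),\mu(t))$ for all $t\in Q$. We shall prove that
\begin{equation}\label{e:goal}
\mu(t)=2a(t)^2\Hn\qquad\text{for all }t\in Q .
\end{equation}
The right-hand side does not depend on the extraction, so this will complete the proof of (i).

Let $E(t):=V(t,a(t))+\mu(t)(\overline U)=\lim_jJ_j(t,\alpha_j(t))$. For $m\in\mathbb N$ put $t_i=i2^{-m}t_*$, and write $a_i,\mu_i,b_i,d_i$ for the corresponding quantities at time $t_i$. Define
\[
\eta_i:=V(t_i,a_{i+1})+\mu_{i+1}(\overline U)-E(t_i).
\]
Testing \ref{E2} at time $t_i$ with $\alpha_j(t_{i+1})$ shows that $\eta_i\ge0$. By \eqref{e:riemann}, $\sum_i\eta_i$ tends to $E(t_*)-E(0)-\int_0^{t_*}P$ as $m\to\infty$. This limit is nonpositive by \ref{E3}. Therefore
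\begin{equation}\label{e:eta}
\lim_{m\to\infty}\sum_i\eta_i=0,\qquad E(t_*)=E(0)+\int_0^{t_*}P(\tau)\dd\tau .
\end{equation}
Unless stated otherwise, we apply Proposition~\ref{p:compare} at time $t_i$ to the pair $\alpha_j(t_i)\le\alpha_j(t_{i+1})$. In that case $\Lambda\ge E(t_i)$ by \ref{E2}.

\smallskip
\textit{Step 3: the dissipation is carried by the crack.} Apply Proposition~\ref{p:compare}(c) with $\alpha_j=\alpha_j'=0$ and $S=\{\hat a>0\}$. By \ref{E2} at $t=0$,
\begin{equation}\label{e:init}
E(0)\le V(0,\hat a)+M(\hat a)\qquad\text{for all }\hat a\in\cD .
\end{equation}
Taking $\hat a=a(0)$ and recalling Proposition~\ref{p:comp}, we get \eqref{e:goal} at $t=0$.

Proposition~\ref{p:compare}(a) gives
\begin{equation}\label{e:nogrowth}
\mu_{i+1}(B)\le\mu_i(B)+\eta_i\qquad\text{if }a_i=a_{i+1}\ \Hn\text{-a.e.\ on }B .
\end{equation}
Let $\Gamma:=\{a(t_*)>0\}$. If $\Hn(B\cap\Gamma)=0$, summing \eqref{e:nogrowth} and using \eqref{e:eta} shows that $\mu(t)(B)=0$ for $t\in Q$. So $\mu(t)=2b(t)^2\chi_\Gamma\Hn$. It remains to prove that the defect vanishes on $\Gamma$.

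\smallskip
\textit{Step 4: no defect where the damage is incomplete.} Fix $\delta\in(0,1)$ and set
\begin{gather*}
S_i:=\Gamma\cap\{a_{i+1}\le1-\delta,\ d_i\le c_\delta\},\qquad\hat b_i:=b_i+(a_{i+1}-a_i)(1+C_\delta d_i),\\
\rho_i:=(b_{i+1}^2-\hat b_i^2)^+\chi_{S_i}.
\end{gather*}
Proposition~\ref{p:compare}(b), with $S=\{\rho_i>0\}$ and $\hat a=a_{i+1}$, gives $2\int\rho_i\dd\Hn\le\eta_i$. By \eqref{e:eta}, $\sum_i\rho_i\to0$ a.e.\ on $\Gamma$ along a subsequence of $m$.

Fix $t\in Q$ and a point $x\in\Gamma$ with $a(t)(x)\le1-\delta$, outside the countably many exceptional null sets. Let $\kappa>0$ satisfy $2\kappa e^{C_\delta}\le c_\delta$. Take $m$ such that $t$ is a node and $\sum_i\rho_i(x)\le\kappa^2$. We claim that at $x$, for $t_i\le t$,
\begin{equation}\label{e:gronwall}
d_i\le e^{C_\delta a_i}\Big(\kappa+\frac1\kappa\sum_{l<i}\rho_l\Big).
\end{equation}
This holds for $i=0$, since $d_0=0$. Assume it for some $i$ with $t_{i+1}\le t$. Then $d_i\le c_\delta$, so $x\in S_i$. If $b_{i+1}\le\kappa$, then $d_{i+1}\le\kappa$. Otherwise $b_{i+1}\le\hat b_i+\rho_i/\kappa$, that is,
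\[
d_{i+1}\le d_i\big(1+C_\delta(a_{i+1}-a_i)\big)+\rho_i/\kappa .
\]
In both cases \eqref{e:gronwall} holds for $i+1$.

Thus $d(t)(x)\le2\kappa e^{C_\delta}$. Letting $\kappa\to0$ and then $\delta\to0$, we find that $d(t)=0$ a.e.\ on $\Gamma\cap\{a(t)<1\}$, for every $t\in Q$.

\smallskip
\textit{Step 5: no defect where the damage is complete.} Let $Z_i:=\{a_i=1\}$. By Step~4, $d_i=0$ a.e.\ on $S:=Z_{i+1}\setminus Z_i$. Proposition~\ref{p:compare}(c) with $\hat a=a_{i+1}$ gives $\mu_{i+1}(S)\le2\Hn(S)+\eta_i$. Adding \eqref{e:nogrowth} for $B=Z_i$, we obtain
\[
\mu_{i+1}(Z_{i+1})-2\Hn(Z_{i+1})\le\mu_i(Z_i)-2\Hn(Z_i)+2\eta_i .
\]
Summing and using \eqref{e:eta} gives $\mu(t)(\{a(t)=1\})\le2\Hn(\{a(t)=1\})$ for $t\in Q$. Since $\mu(t)\ge2a(t)^2\Hn$, this proves \eqref{e:goal}. Hence (i) holds, and $E=\cE$.

\smallskip
\textit{Step 6: stability and energy balance.} The defect now vanishes at every time. Given $\hat a\ge a(t)$, apply Proposition~\ref{p:compare}(c) at time $t$, with $\alpha_j=\alpha_j'=\alpha_j(t)$ and $S=\{\hat a>a(t)\}$. By \ref{E2} we get $\cE(t)\le V(t,\hat a)+M(\hat a)$. With \eqref{e:init}, this is (iv).

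The $C^1$ function
\begin{equation}\label{e:touch}
\tau\mapsto W(\tau,\varphi(t),a(t))-V(\tau,a(t))
\end{equation}
is nonnegative and vanishes at $\tau=t$, so its derivative vanishes there. This means that $P(t)=\int_\Omega Df\homm(\nabla u(t))\cdot\nabla\dot w(t)\dd x$. Now (v) follows from \eqref{e:eta}.

\smallskip
\textit{Step 7: memory.} Put $s(t):=|[u(t)]|$. We have $\mathsf a(s(t))\in\cD$, because $2\mathsf a(s)^2\le s$. Test (iv) with $\varphi(t)$ and $a(t)\vee\mathsf a(s(t))$. By \eqref{e:dg}, $a(t)\ge\mathsf a(s(t))$, and \eqref{e:init} gives equality at $t=0$. Hence $\bar a:=\mathsf a(\mathsf m(t_*))$ satisfies $a(0)\le\bar a\le a(t_*)$.

Write $s_i=s(t_i)$, and test (iv) at time $t_i$ with $\varphi(t_{i+1})$ and $a_i\vee\mathsf a(s_{i+1})$. The functions \eqref{e:touch} have equicontinuous derivatives, so $W(t_i,\varphi(t_{i+1}),a_{i+1})\le V(t_i,a_{i+1})+o(2^{-m})$, uniformly in $i$. It follows that
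\[
\int_\Gamma\Big(g(s_{i+1},a_{i+1})-g\big(s_{i+1},a_i\vee\mathsf a(s_{i+1})\big)\Big)\dd\Hn\le\eta_i+o(2^{-m}).
\]
By \eqref{e:dg} the integrand is nonnegative. Where $\bar a<1$ we have $s_{i+1}\le\varsigma(\bar a)$, so there the integrand is at least $\int_{a_i\vee\bar a}^{a_{i+1}\vee\bar a}|k'|(\varsigma-\varsigma(\bar a))\dd r$. Summing over $i$ and letting $m\to\infty$ gives
\[
\int_{\Gamma\cap\{\bar a<1\}}\int_{\bar a}^{a(t_*)}|k'(r)|\big(\varsigma(r)-\varsigma(\bar a)\big)\dd r\dd\Hn=0 .
\]
Since $\varsigma$ is strictly increasing, $a(t_*)=\bar a$. This proves (vi).
\end{proof}

\section{Oscillating strength}
In the example below, the damage first develops along a weak zigzag. Irreversibility then prevents it from reaching the optimal straight profile.

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Let $R=10^5$, $\zeta(y_1):=\frac14\operatorname{dist}(y_1,R\mathbb Z)$, and $\ell:=\sqrt{17}/4$. Let $Z$ be the set of points $y$ with $\operatorname{dist}(y_2\pm\zeta(y_1),R\mathbb Z)<\frac12$ for at least one sign. Put $c=1$ on $Z$ and $c=2$ elsewhere. Then $c$ is $R$-periodic and even in $y_2$. On each period of a horizontal line, $Z$ occupies a fraction at most $16/R$.

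Take $\eps=\eps_j=1/(Rj)$. Write $V_j(t,\alpha)=t\sigma_j(\alpha)$. Here $\sigma_j(\alpha)$ is the infimum of $\int_\Omega c(x/\eps)k(\alpha)|\nabla u|\dd x$ over $u\in W^{1,1}(U)$ equal to $0$ below $\Omega$ and to $1$ above it, and $k(r)=(1-r)^2$.

\smallskip
\textit{Step 1: evolutions confined near a segment.} Let $\beta\in\cA$ and $\eps^{1/4}\le h_0\le\frac1{20}$. For large $j$ we construct $\hat\beta\in\cA$, with $\hat\beta\ge\beta$ on $\{|x_2|\le h_0\}$ and $\hat\beta=0$ on $\{|x_2|\ge3h_0\}$, such that
\begin{equation}\label{e:fold}
\sigma_j(\hat\beta)\le\sigma_j(\beta),\qquad M_j(\hat\beta)\le(1+C\sqrt\eps)M_j(\beta).
\end{equation}
Take $h\in\eps R\mathbb N\cap[h_0,2h_0]$, and let $l_0$ be the least even integer with $(2l_0+1)h\ge1$. For $|x_2|\le h$ and $|l|\le l_0$ put $\pi_l(x):=(x_1,2lh+(-1)^lx_2)$. These isometries preserve $c(\cdot/\eps)$. Define $\hat\beta:=\max_l\beta\circ\pi_l$ on $\{|x_2|\le h\}$. Its energy in this strip is at most $M_j(\beta)$.

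If $u$ competes for $\sigma_j(\beta)$, then $\hat u:=\sum_l(-1)^lu\circ\pi_l$ equals $0$ at $x_2=-h$ and $1$ at $x_2=h$, by telescoping. Extending $\hat u$ by these constants proves the first inequality in \eqref{e:fold}.

Extend $\hat\beta$ by reflection across $x_2=\pm h$, and cut it off linearly over a distance $\eps$. The extra cost is bounded by a constant times the energy of $\beta$ within distance $\eps$ of the lines $x_2=(2l\pm1)h$, $|l|\le l_0$. For fixed $l$ and sign, these neighbourhoods are disjoint as $h$ varies. There are $O(1/h_0)$ values of $l$ and at least $h_0/(2\eps R)$ values of $h$. So for some $h$ the extra cost is at most $C\eps h_0^{-2}M_j(\beta)$, and \eqref{e:fold} follows.

Now choose $m_j\to\infty$ with $3^{m_j}\eps^{1/4}\to0$. At step $i$ of the scheme in Remark~\ref{r:incr}, take a minimiser $\beta$ up to an error $\sqrt\eps$, and replace it by $\hat\beta$ with $h_0=3^i\eps^{1/4}$. The constraint $\alpha^i\ge\alpha^{i-1}$ is preserved, the energies stay bounded, and the error is $O(\sqrt\eps)=o(1/m_j)$. For any $T$, this yields phase-field evolutions supported in strips shrinking to the segment.

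\smallskip
\textit{Step 2: the weak layers are damaged at time $1$.} The function $\beta:=r\exp\big(-|x_2-\eps\zeta(x_1/\eps)|/(\ell\eps)\big)$ satisfies $M_j(\beta)\le2\ell r^2$ and $\sigma_j(\beta)\le\ell k(r)$. In particular $\sigma_j\le\ell$. Testing \ref{E2} with $\alpha_j(t)\vee\beta$ and optimising in $r$ gives
\begin{equation}\label{e:sigma}
\sigma_j(\alpha_j(t))\le\frac{2\ell}{t+2}+\frac{\varrho_j}t .
\end{equation}
By \ref{E3}, $\limsup_jJ_j(1,\alpha_j(1))\le2\ell\log\frac32<0.85$.

For $\alpha\in\cA$ let $\bar\rho(x_1)$ be the maximum of $\alpha(x_1,\cdot)$ on $[-1,1]$. Let $\rho(x_1)$ be its supremum on the part of this segment lying in $\eps Z$. Put $M'_j(\alpha):=\eps\int_U|\partial_1\alpha|^2\dd x$. Minimising on vertical lines gives
\begin{equation}\label{e:lines}
\begin{gathered}
M_j(\alpha)\ge M_j'(\alpha)+2\tanh(1/\eps)\int_0^1\bar\rho^2\dd x_1,\\
\sigma_j(\alpha)\ge\int_0^1\min\{k(\rho),2k(\bar\rho)\}\dd x_1 .
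\end{gathered}
\end{equation}
Since $2k(\bar\rho)+2\bar\rho^2\ge1$ and $k(\rho)\ge1-2\rho$, we get $J_j(1,\alpha)\ge1-2\int\rho-o(1)$. Hence, for large $j$,
\begin{equation}\label{e:rho}
\int_0^1\rho^2\dd x_1\ge\frac1{200}
\end{equation}
holds for $\alpha=\alpha_j(1)$. By irreversibility it also holds for $\alpha=\alpha_j(T)$, if $T\ge1$.

\smallskip
\textit{Step 3: excess of dissipation.} Let $\alpha=\alpha_j(T)$, $M=M_j(\alpha)$, and $M'=M_j'(\alpha)$. Let $\bar\alpha$ be the average of $\alpha$ in $x_1$ over each period $\eps R$. Each vertical section of $\eps Z$ is a union of intervals of length $\eps$, and on such an interval $I$
\[
\sup_I\bar\alpha^2\le2\int_I\big(\bar\alpha^2/\eps+\eps|\partial_2\bar\alpha|^2\big)\dd x_2 .
\]
Moreover $\|\alpha-\bar\alpha\|_2\le R\sqrt{\eps M'}$ and $\|\partial_2(\alpha-\bar\alpha)\|_2\le\sqrt{M/\eps}$. Hence $\int_0^1\sup_{x_2}(\alpha-\bar\alpha)^2\dd x_1\le3R\sqrt{MM'}$. Using the bound $16/R$ and Jensen's inequality, we obtain
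\[
\int_0^1\rho^2\dd x_1\le\frac{64}RM+6R\sqrt{MM'} .
\]
If $M\le3$, this and \eqref{e:rho} give $M'\ge c_0$, with $c_0>0$ independent of $T$ and $j$.

By \eqref{e:sigma} and \eqref{e:lines}, $\int_0^1(1-\bar\rho)^2\dd x_1\le2\ell/(T+2)+o(1)$. The first inequality in \eqref{e:lines} now yields
\[
\liminf_jM_j(\alpha_j(T))\ge\min\Big\{3,\ c_0+2\Big(1-\sqrt{\tfrac{2\ell}{T+2}}\Big)^2\Big\},
\]
which exceeds $2$ when $T$ is large.
\end{proof}

\end{document}
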